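\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bir}{\dashrightarrow}
\newcommand{\Mm}{{\bf M}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ddiv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

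\begin{document}

\title[Termination with scaling for 4-fold g-pairs in char $p>0$]{Termination with scaling for fourfold generalized pairs in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14E30, 14B05, 14G17.}
\keywords{Minimal model program. Positive characteristic. Fourfolds. Termination.}

\begin{abstract}
Fix an algebraically closed field $\Kk$ of any characteristic $p>0$. We prove that the minimal model program with scaling of a very general ample divisor terminates for projective $\Qq$-factorial NQC klt generalized pairs of dimension at most four over $\Kk$ which admit a log resolution. No bigness or effectivity is assumed, and resolution of singularities is not assumed for any other model. In arbitrary dimension, we prove that only finitely many flipping or flipped loci of such a program meet the smooth locus. The main new input is a local theorem: across a flip which meets the smooth locus, log discrepancies bounded in terms of the dimension sweep out a dense subset of $\Rr/\Zz$.
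\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All varieties in this paper are defined over an algebraically closed field $\Kk$ of characteristic $p>0$. The primes $2$, $3$, and $5$ are allowed.

In characteristic $0$, \cite{BCHM10} proved that the minimal model program (MMP) with scaling terminates for klt pairs with big boundary. The existence of minimal models without bigness was obtained recently in \cite{OAI26}. Its proof rests on a local ``phase theorem'', which uses complements, the boundedness of Fano varieties, and stable degenerations. These tools are not available in characteristic $p$.

In characteristic $p$, the threefold MMP is known for $p>3$ \cite{HX15,Bir16,BW17,HW22a}, with partial results for $p=2,3$ \cite{GNT19,HW22b}. For $p>5$, Yang, Ye, and Zhang \cite{YYZ24} proved the termination of flips for pseudo-effective NQC lc generalized threefold pairs. Much less is known for fourfolds. The results of \cite{HW23,Wal26} assume that $p>5$ and that all birational models have log resolutions, and they concern special relative situations or effective log canonical divisors.

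We study termination beyond dimension three without these assumptions. Our first result is the following.

\begin{thm}[Termination with scaling in dimension four]\label{thm: fourfold}
Let $(X,B,\Mm)$ be a projective $\Qq$-factorial NQC klt generalized pair of dimension $\leq 4$ which admits a log resolution, and let $A$ be an ample $\Rr$-divisor on $X$. Then there is no infinite $(K_X+B+\Mm_X)$-MMP with scaling of $A$ whose scaling numbers are not eventually constant.

In particular, if the class of $A$ lies outside a countable union of hyperplanes in $N^1(X)_{\Rr}$, then every $(K_X+B+\Mm_X)$-MMP with scaling of $A$ terminates.
\end{thm}

Only the initial pair needs a log resolution. So the theorem is unconditional for smooth projective fourfolds, for log smooth klt fourfold pairs, and in dimension three. It follows from a statement which holds in every dimension.

\begin{thm}[Finiteness of flips meeting the smooth locus]\label{thm: smooth locus}
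Let $(X,B,\Mm)$ be a projective $\Qq$-factorial NQC klt generalized pair of any dimension which admits a log resolution. Let
$$X=X_0\bir X_1\bir X_2\bir\cdots$$
be an infinite $(K_X+B+\Mm_X)$-MMP with scaling of an ample $\Rr$-divisor whose scaling numbers are not eventually constant. Then for $i\gg 0$, the map $X_i\bir X_{i+1}$ is a flip, and its flipping locus $F_i$ and flipped locus $F_i^+$ satisfy:
\begin{enumerate}
\item $F_i\subset\Sing X_i$ and $F_i^+\subset\Sing X_{i+1}$;
\item $F_i$ and $F_i^+$ have codimension $\geq 3$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor: small sing}
Let $(X,B,\Mm)$ be as in Theorem \ref{thm: smooth locus} and let $n=\dim X$. Then an MMP with scaling of a very general ample $\Rr$-divisor terminates if $\dim\Sing X_i\leq\frac n2-1$ for all $i$.
\end{cor}

\begin{rem}
We do not construct contractions or flips. Theorem \ref{thm: fourfold} shows that carrying out the individual steps is the only remaining obstacle to finding a minimal model or a Mori fiber space for a smooth projective fourfold. We also do not treat arbitrary sequences of flips or lc pairs, so Theorem \ref{thm: fourfold} does not contain \cite[Theorem 1.1]{YYZ24}. In dimension $\geq 5$, the flips which lie in the singular locus on both sides remain to be excluded.
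\end{rem}

The proof depends on the following local result, which takes the place of the phase theorem of \cite{OAI26}. See Section \ref{sec: prelim} for the terminology.

\begin{thm}[Discrepancies across a flip]\label{thm: local}
Let $X\to Z\leftarrow X^+$ be a flip diagram with $X$ and $X^+$ klt of dimension $n$. Assume that $\Exc(X/Z)\not\subset\Sing X$ or $\Exc(X^+/Z)\not\subset\Sing X^+$. Let $D_1=-K_X,D_2,\dots,D_\rho$ be Weil divisors on $X$ with strict transforms $D_j^+$ on $X^+$. Let $C\subset X$ be a curve contracted over $Z$, and assume that $\ell:=(D_j\cdot C)_j\in\Qq^\rho$ is non-zero. For an integral valuation $u$ with a center on $Z$, put
\begin{align*}
z(u)&:=(a(u,X),u(D_2),\dots,u(D_\rho)),\\
z^+(u)&:=(a(u,X^+),u(D_2^+),\dots,u(D_\rho^+)).
\end{align*}
Then for any $\theta\in\Rr$ and $\epsilon>0$, there exist such a valuation $u$, a point $z=(z_1,\dots,z_\rho)$ of the segment $[z(u),z^+(u)]$, and $\theta'\in(\theta-\epsilon,\theta+\epsilon)$, such that
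$$z\equiv\theta'\ell \pmod{\Zz^\rho}\qquad\text{and}\qquad z_1<n+\rho+\epsilon.$$
\end{thm}

The bound does not depend on the singularities through which the flipping curves pass. To prove it, we map a family of curve germs to the spectrum of the section ring of the flip. If the special fiber has $r$ branches and $\delta$-invariant $\delta$, then a dimension count gives $r$ valuations whose log discrepancies add up to at most $(n+\rho)\delta$. A smooth point of the flipping locus lets us add many branches, each of which increases $\delta$ by one. The Frobenius morphism lets us prescribe their residues modulo $\Zz$.

This construction is modeled on Mori's use of Frobenius \cite{Mor79} and on the combs of \cite{KMM92}. The description of a flip by its section ring is that of \cite{Tha96}, and the dimension count uses standard ideas on arc spaces \cite{DL99,Dri02}. For related bounds on minimal log discrepancies, which are not used here, see \cite{Lan26}. The global strategy, which is to show that limits of discrepancies form a countable set, is due to \cite[Section 3]{OAI26}. Section \ref{sec: limits} carries that argument over to characteristic $p$.

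\section{Preliminaries}\label{sec: prelim}

Our terminology is that of \cite{KM98,BZ16}. Prime divisors over a variety are taken on normal birational models, so that no resolution is needed to define discrepancies.

\subsection{Valuations}

\begin{defn}
An \emph{integral valuation} of a function field over $\Kk$ is a valuation $u=c\ord_E$, where $E$ is a prime divisor on a normal model and $c\in\Zz_{\geq 0}$. The trivial valuation is included. For a non-zero rational top form $\alpha$, we put
$$a_\alpha(u):=c(1+\ord_E\alpha)\in\Zz.$$
Log discrepancies are extended to integral valuations by homogeneity. For an $\Rr$-Cartier $\Rr$-divisor $D$, we write $u(D)$ for the value of $u$ on the pullback of $D$.
\end{defn}

We have $a_{f\alpha}(u)=a_\alpha(u)+u(f)$. If $K_X=\ddiv\alpha$ is $\Qq$-Cartier, then $a(u,X)=a_\alpha(u)-u(K_X)$.

\begin{lem}\label{lem: restriction}
Let $F$ be a function field over $\Kk$, $\alpha$ a non-zero top form of $F$, and $w$ an integral valuation of the purely transcendental extension $F(y_1,\dots,y_k)$. Then $u:=w|_F$ is an integral valuation, and
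$$a_{\alpha\wedge d\log y_1\wedge\dots\wedge d\log y_k}(w)\geq a_\alpha(u).$$
\end{lem}
\begin{proof}
The first claim follows from Abhyankar's inequality. Write $u=c\ord_E$, where $E=\ddiv t$ is a smooth divisor on a smooth model $V$. Shrinking $V$, we may assume that $t^{-a_\alpha(\ord_E)}\alpha$ generates $\omega_V(E)$. The inequality holds because $V\times(\mathbb P^1)^k$, together with the pullbacks of $E$ and of the toric boundary, is an lc pair.
\end{proof}

\subsection{Generalized pairs}

\begin{defn}
A projective generalized pair $(X,B,\Mm)$ is \emph{NQC} if $\Mm=\sum\mu_k\Mm_k$, where $\mu_k>0$ and the $\Mm_k$ are nef b-Cartier b-divisors. A \emph{log resolution} of $(X,B,\Mm)$ is a projective birational morphism $\pi: Y\to X$ such that $Y$ is smooth, $\Mm$ descends to $Y$, and $\Exc(\pi)\cup\pi^{-1}_*B$ is a divisor with simple normal crossing support.
\end{defn}

Suppose that $X$ is $\Qq$-factorial and $B=\sum b_jB_j$ with $b_j>0$. Then
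\begin{equation}\label{eq: discrepancy}
a(u,X,B,\Mm)=a(u,X)-\sum b_ju(B_j)-\sum\mu_k\big(u(\Mm_{k,X})-u(\Mm_k)\big).
\end{equation}
Here $u(\Mm_k)$ is an integer, and $u(\Mm_{k,X})\geq u(\Mm_k)$ by the negativity lemma. In particular, $X$ is klt if $(X,B,\Mm)$ is klt.

If $(X,B,\Mm)$ is klt and has a log resolution $Y$, then there exists $\epsilon_0>0$ such that
\begin{equation}\label{eq: uniform klt}
a(u,X,B,\Mm)\geq\epsilon_0\,a(u,Y)\quad\text{for all }u.
\end{equation}
Moreover, only finitely many prime divisors that are exceptional over $X$ have log discrepancy $\leq 1$ (cf.\ \cite[Corollary 2.31, Proposition 2.36]{KM98}).

\subsection{MMP with scaling}

\begin{defn}
A projective birational morphism $X\to Z$ of normal quasi-projective varieties, with $X$ $\Qq$-factorial, is \emph{extremal} if it is not an isomorphism and every $\Qq$-divisor on $X$ is $\Qq$-linearly equivalent over $Z$ to a multiple of one ample$/Z$ divisor $G$ (cf.\ \cite[Theorem 3.7(4)]{KM98}). A \emph{flip diagram} $X\to Z\leftarrow X^+$ consists of two small extremal morphisms such that the strict transform of $-G$ is ample$/Z$.
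\end{defn}

\begin{defn}
Let $(X,B,\Mm)$ be a projective $\Qq$-factorial klt generalized pair and $A$ an ample $\Rr$-divisor. A \emph{$(K_X+B+\Mm_X)$-MMP with scaling of $A$} is a sequence $X=X_0\bir X_1\bir\cdots$ of divisorial contractions and flips between projective $\Qq$-factorial varieties with the following property. Let $B_i,A_i$ be the images of $B,A$ on $X_i$. There are \emph{scaling numbers} $\lambda_0\geq\lambda_1\geq\dots>0$ such that $K_{X_i}+B_i+\Mm_{X_i}+\lambda_iA_i$ is nef, and the $i$-th step is given by an extremal morphism $X_i\to Z_i$ on which this divisor is numerically trivial and $K_{X_i}+B_i+\Mm_{X_i}$ is anti-ample.
\end{defn}

We write $a_i(u):=a(u,X_i,B_i,\Mm)$. By the negativity lemma, $a_i(u)\leq a_{i+1}(u)$. For a flip, the inequality is strict if the center of $u$ lies in the flipping or the flipped locus \cite[Lemma 3.38]{KM98}. Only finitely many steps are divisorial.

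\begin{lem}[cf.\ \cite{Kol21}]\label{lem: general A}
If the class of $A$ lies outside a countable union of hyperplanes depending only on $(X,B,\Mm)$, then $\lambda_{i+1}<\lambda_i$ whenever the $i$-th step is a flip which is followed by another step.
\end{lem}
\begin{proof}
Put $D:=K_X+B+\Mm_X$. Curves contracted by $X_i\to Z_i$ and by $X_{i+1}\to Z_{i+1}$ define rational linear forms $\phi,\phi'$ on $N^1(X)_\Rr$. Both are negative on $D$, and they have opposite signs on the strict transform of an ample divisor on $X_{i+1}$. So they are not proportional. If $\lambda_i=\lambda_{i+1}$, then the non-zero form $\phi'(D)\phi-\phi(D)\phi'$ vanishes on $A$. There are countably many such forms.
\end{proof}

\section{Technical preparations}\label{sec: technical}

In this section, $X\to Z\leftarrow X^+$, $D_1,\dots,D_\rho$, and $\ell$ are as in Theorem \ref{thm: local}, and $Z$ is affine. The assumption on the exceptional loci is not used until Section \ref{sec: local}.

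\subsection{The section ring of a flip}

For $m\in\Zz^\rho$, put $D_m:=\sum m_jD_j$. We define
$$S:=\bigoplus_{m\in\Zz^\rho}S_m,\qquad S_m:=H^0(X,D_m)\,y^m\subset\Kk(X)[y_1^{\pm1},\dots,y_\rho^{\pm1}].$$
The divisor $D_m$ is semi-ample if $\ell\cdot m\geq 0$, and ample if $\ell\cdot m>0$. The divisor $D_m^+$ is semi-ample if $\ell\cdot m\leq 0$. Hence $S$ is a finitely generated domain of dimension
$$d:=n+\rho.$$
The torus torsor $W:=\Spec_{X_\sm}\bigoplus\Oo(D_m)$ over the smooth locus $X_\sm$ is a smooth open subset of $\Spec S$, and $\Gamma(W,\Oo_W)=S$. We call a homogeneous element $g\in S$ \emph{admissible} if $\{g\neq 0\}\subset W$.

Write $K_X=\ddiv\eta$. Since $D_1=-K_X$, the form
$$\omega:=y_1\,\eta\wedge d\log y_1\wedge\dots\wedge d\log y_\rho$$
generates $\omega_W$. It is homogeneous of degree $e_1:=(1,0,\dots,0)$.

For $\xi\in\Rr^\rho$, we say that a valuation $w$ of $\Frac S$ is \emph{$\xi$-regular} if $w(g)+\xi\cdot m\geq 0$ for all $m$ and all $g\in S_m$. We use the same word for a homomorphism $\gamma: S\to L((\tau))$ such that $\ord\circ\gamma$ satisfies these inequalities.

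\begin{lem}\label{lem: segment}
Let $w$ be a $\xi$-regular integral valuation and $u:=w|_{\Kk(X)}$. Then:
\begin{enumerate}
\item $u$ has a center on $Z$, and there exists $z\in[z(u),z^+(u)]$ such that $z\equiv\xi\pmod{\Zz^\rho}$ and $0\leq z_1\leq a_\omega(w)+\xi\cdot e_1$.
\item If $\xi=0$ and $w$ is non-trivial, then $a_\omega(w)\geq 1$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $u\geq 0$ on $S_0=\Oo(Z)$. Put $\zeta:=\xi+(w(y_j))_j$. Then $u(f)+\zeta\cdot m\geq 0$ for all $f\in H^0(X,D_m)$. By semi-ampleness,
$$\zeta\cdot m\geq u(D_m)\ \text{ if }\ell\cdot m\geq 0,\qquad \zeta\cdot m\geq u(D^+_m)\ \text{ if }\ell\cdot m\leq 0.$$
Thus $\zeta-(u(D_j))_j\in\Rr_{\geq0}\ell$ and $\zeta-(u(D^+_j))_j\in\Rr_{\leq0}\ell$. So $z:=\zeta+a_\eta(u)e_1$ lies on $[z(u),z^+(u)]$. By Lemma \ref{lem: restriction}, $a_\omega(w)\geq a_\eta(u)+w(y_1)$. Since $X$ and $X^+$ are klt, $z_1\geq 0$, and $z_1>0$ if $u$ is non-trivial. This proves (1).

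As $a_\omega(w)$ is an integer, (2) follows when $u$ is non-trivial. If $u$ is trivial and $\xi=0$, then $w(y_j)=0$ for all $j$. Hence $w$ has a center on $W$, and $a_\omega(w)=a(w,W)\geq 1$.
\end{proof}

\subsection{Taylor expansion}

\begin{lem}\label{lem: taylor}
Given finitely many points of $W$, not necessarily closed, there exist an admissible $h\in S$ vanishing at none of them, and homogeneous $x_1,\dots,x_d\in S$, with the following properties.
\begin{enumerate}
\item $\Kk[x_1,\dots,x_d]\to S[1/h]$ is \'etale. Thus $dx_1\wedge\dots\wedge dx_d=J\omega$, where $J\in S$ divides a power of $h$ and $\deg J=\sum\deg x_j-e_1$.
\item There are a power $H=h^{N_0}$, $N_0\geq1$, and a $\Kk$-algebra homomorphism $\Theta: S\to S[[t_1,\dots,t_d]]$, homogeneous for $\deg t_j:=\deg x_j-\deg H$, such that
$$\Theta(x_j)=x_j+Ht_j,\qquad \Theta(g)-g\in hJ\cdot(t_1,\dots,t_d)\quad\text{for all }g\in S.$$
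\end{enumerate}
\end{lem}
\begin{proof}
Choose an open subset $U\subset X_\sm$ which contains the images of the given points, has \'etale coordinates, and on which $D_j=\ddiv f_j$ for each $j$. Let $h$ be a section of a sufficiently ample Cartier divisor $D_m$ which vanishes on $X\setminus U$ and not at these images. Then $S[1/h]$ is the Laurent polynomial ring in the $y_j/f_j$ over $\Oo(X_h)$. The \'etale coordinates of $U$ and the $y_j/f_j$ are \'etale coordinates of $S[1/h]$. They remain so after multiplication by $h^{pN}$, and they then lie in $S$ if $N\gg0$. This proves (1).

By \'etaleness, there is a unique homomorphism $\Theta_0: S[1/h]\to S[1/h][[t]]$ lifting the identity with $\Theta_0(x_j)=x_j+t_j$. By uniqueness it is torus-equivariant. Write $S[1/h]=\Kk[x,g_1,\dots,g_k]/(P_1,\dots,P_k)$ with $\det(\partial P/\partial g)$ invertible. The vector $\Delta:=(\Theta_0(g_i)-g_i)_i$ satisfies an equation $\Delta=\Phi(t,\Delta)$, where $\Phi$ is a polynomial map over $S[1/h]$ whose monomials lie in $(t)+(\Delta)^2$. By induction on $|\alpha|$, the coefficient of $t^\alpha$ in $\Delta$ is a polynomial of degree $\leq 2|\alpha|-1$ in the coefficients of $\Phi$.

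Hence there is $c$ such that the coefficient of $t^\alpha$ in $\Theta_0(g)$ lies in $h^{-c|\alpha|}S$ for $g$ in a finite set of generators of $S$, and therefore for all $g\in S$. We obtain $\Theta$ by substituting $Ht_j$ for $t_j$, where $H$ is a power of $h$ divisible by $h^{c+1}J$.
\end{proof}

\subsection{Arcs and discrepancies}

The next lemma is one direction of the change of variables formula of \cite{DL99}. We prove it in a form which needs no resolution.

\begin{lem}\label{lem: arc}
Keep the notation of Lemma \ref{lem: taylor}. Let $L\supset\Kk$ be a field and $\gamma: S\to L((\tau))$ a $\xi$-regular $\Kk$-algebra homomorphism with $\gamma(h)\neq 0$. Put $b_j:=\lfloor\xi\cdot\deg x_j\rfloor$, and let $N>\ord\gamma(H)+\xi\cdot\deg H$ be an integer. Suppose that the coefficients of $1,\tau,\dots,\tau^{N-1}$ in the power series $\tau^{b_j}\gamma(x_j)$, $1\leq j\leq d$, generate a field of transcendence degree $dN-c$ over $\Kk$. Then there exists a $\xi$-regular integral valuation $w$ such that $w(h)=\ord\gamma(h)$ and
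$$a_\omega(w)+\ord\gamma(J)+\sum b_j\leq c.$$
\end{lem}
\begin{proof}
\noindent\textbf{Step 1}. We first make the higher coefficients generic.

Enlarge $L$. Let $\tilde x_j\in L[[\tau]]$ agree with $\tau^{b_j}\gamma(x_j)$ modulo $\tau^N$, all remaining coefficients being algebraically independent over the original field $L$. Put $t_j:=(\tau^{-b_j}\tilde x_j-\gamma(x_j))/\gamma(H)$. Then $\ord t_j+\xi\cdot\deg t_j>0$. So we may apply $\gamma$ to the coefficients of $\Theta$ and substitute these $t_j$. The result is a $\xi$-regular homomorphism which sends $x_j$ to $\tau^{-b_j}\tilde x_j$ and gives the same orders to $h$ and $J$. We replace $\gamma$ by it.

The $\tilde x_j$ are algebraically independent over $\Kk(\tau)$, so $\gamma$ embeds $(\Frac S)(\tau)$ in $L((\tau))$. Let $\tilde w$ be the restriction of $\ord$ to this field. For every $k\geq N$, the coefficients of the $\tilde x_j$ modulo $\tau^k$ have transcendence degree $dk-c$.

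\medskip

\noindent\textbf{Step 2}. We bound the Jacobian on a smooth model.

The extension $\Kk[\tau]_{(\tau)}\subset L[[\tau]]$ preserves the uniformizer and has separable residue field extension. By N\'eron's smoothening by dilatations \cite[Sections 3.3 and 3.6]{BLR90}, there is an affine model $V$ of $(\Frac S)(\tau)$, smooth over $\Kk[\tau]$, such that $\tilde x_j\in\Oo(V)\subset L[[\tau]]$. Let $v_1,\dots,v_d$ be relative \'etale coordinates near the center of $\tilde w$, and let $e:=\tilde w(\det(\partial\tilde x/\partial v))$.

We claim that $e\leq c$. Take $k>\max\{2e,N\}$. The sections of $V$ over $\Kk[\tau]/(\tau^k)$ form a smooth scheme of dimension $dk$, which $\tilde x$ maps to the corresponding scheme for $\mathbb A^d$. The fiber through our section contains all sections $v+\nu$ such that $(\partial\tilde x/\partial v)\nu\equiv 0$ modulo $\tau^k$. Indeed, such a $\nu$ is divisible by $\tau^{k-e}$, so higher order terms vanish. By the Smith normal form, these $\nu$ form a vector space of dimension $e$. Thus $dk-c\leq dk-e$.

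\medskip

\noindent\textbf{Step 3}. We conclude.

If the center of $\tilde w$ is not a component of $\{\tau=0\}$, then near its generic point it is given by $\tau=v_1=\dots=v_i=0$ for suitable coordinates and some $i\geq1$. Adjoining $v_1/\tau,\dots,v_i/\tau$ gives another model as in Step 2 and increases $e$. So we may assume that $\tilde w$ is the order along a component of $\{\tau=0\}$. Then $a_\alpha(\tilde w)=e\leq c$ for
$$\alpha:=d\tilde x_1\wedge\dots\wedge d\tilde x_d\wedge d\log\tau=\tau^{\sum b_j}J\,\omega\wedge d\log\tau.$$
By Lemma \ref{lem: restriction}, $w:=\tilde w|_{\Frac S}$ has the required properties.
\end{proof}

\subsection{Deformation of test surfaces}

\begin{defn}\label{defn: test}
A \emph{test surface} consists of the following data.
\begin{enumerate}
\item A complete normal Noetherian local $\Kk$-algebra $(\Oo,\mm)$ of dimension $2$ with residue field $\Kk$, and $0\neq s\in\mm$ such that $\Oo/s$ is reduced. We denote the branches of $\{s=0\}$ by $C_1,\dots,C_r$, and the colength of $\Oo/s$ in its normalization $\prod_l\Kk[[\sigma_l]]$ by $\delta$.
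\item Weil divisors $\Gamma_1,\dots,\Gamma_\rho$ on $\Spec\Oo$ whose supports contain no $C_l$. We put $\Gamma_m:=\sum m_j\Gamma_j$ and $\Oo_m:=\Oo(\Gamma_m)\subset\Frac\Oo$.
\item A $\Kk$-algebra homomorphism $\psi: S\to\Frac\Oo$ with $\psi(S_m)\subset\Oo_m$ for all $m$. We require that for every prime $\pp\subset\Oo$ of height one, there is an admissible $g$ such that $\psi(g)$ generates $\Oo_{\deg g}$ at $\pp$.
\end{enumerate}
We put $\xi_l:=(\Gamma_j\cdot C_l)_j\in\Qq^\rho$, using Mumford's intersection numbers on $\Spec\Oo$.
\end{defn}

\begin{prop}\label{prop: count}
For any test surface, there exist $\xi_l$-regular integral valuations $w_l$ of $\Frac S$, $1\leq l\leq r$, such that
$$\sum_{l=1}^r\big(a_\omega(w_l)+\xi_l\cdot e_1\big)\leq d\delta.$$
\end{prop}
\begin{proof}
The generic points of the $C_l$ are mapped by $\psi$ to $W$. Apply Lemma \ref{lem: taylor} to their images, and put $n_j:=\deg x_j$ and $b_{l,j}:=\lfloor\xi_l\cdot n_j\rfloor$. For a function $f$ which is a unit at the generic point of $C_l$, let $\ord_lf$ be the order in $\sigma_l$ of its restriction to $C_l$. We set
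\begin{align*}
e&:=\sum_l\big(\ord_l\psi(J)+\xi_l\cdot\deg J\big),\\
e_0&:=\max_l\big(\ord_l\psi(h)+\lfloor\xi_l\cdot\deg h\rfloor\big),\qquad N:=N_0(e_0+1).
\end{align*}

\noindent\textbf{Step 1}. We choose finite-dimensional spaces of values for the $x_j$.

Since $\Oo_m$ is reflexive, $\Oo_m/s$ embeds in $\prod_l\Kk((\sigma_l))$. Effective divisors without common components have non-negative intersection number. So the image lies in $\tilde\Oo_m:=\prod_l\sigma_l^{-\lfloor\xi_l\cdot m\rfloor}\Kk[[\sigma_l]]$.

Choose $f\in\Oo_m$ vanishing on no $C_l$. The colength of $f\cdot(\Oo/s)$ in $\Oo_m/s$ is $(\ddiv f+\Gamma_m)\cdot\ddiv s=\sum_l(\ord_lf+\xi_l\cdot m)$. Its colength in $\tilde\Oo_m$ is $\delta+\sum_l(\ord_lf+\lfloor\xi_l\cdot m\rfloor)$. Therefore $\Oo_m/s$ has colength
\begin{equation}\label{eq: colength}
\delta_m:=\delta-\sum_l\big(\xi_l\cdot m-\lfloor\xi_l\cdot m\rfloor\big)
\end{equation}
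in $\tilde\Oo_m$.

Fix $N_1\gg0$, so that in particular $N_1+b_{l,j}\geq N(e_0+1)$ for all $l,j$. Let $\tilde P_j\subset\tilde\Oo_{n_j}$ be the space of $r$-tuples of Laurent polynomials of degree $<N_1$. The subspace $\tilde P_j\cap(\Oo_{n_j}/s)$ has codimension $\delta_{n_j}$ in $\tilde P_j$. Lifting a basis of it, we get a free $\Kk[[s]]$-module $P_j\subset\Oo_{n_j}$. The total rank of the $P_j$ is
$$\kappa:=\sum_j(\dim\tilde P_j-\delta_{n_j}).$$

The quotient of $\Oo_{n_j}$ by $\psi(H)\mm\Oo_{\deg t_j}$ is finite over $\Kk[[s]]$. As $N_1\gg0$, $P_j$ surjects onto it by Nakayama's lemma. So there are $t_j\in\mm\Oo_{\deg t_j}$ with $\psi(x_j)+\psi(H)t_j\in P_j$. Substituting them in $\Theta$, we obtain a homomorphism $\psi'$ with $\psi'(S_m)\subset\Oo_m$ and $\psi'(x_j)\in P_j$. The elements $\psi'(h)/\psi(h)$ and $\psi'(J)/\psi(J)$ are units of $\Oo$.

The homomorphism $\psi'$ still satisfies Definition \ref{defn: test}(3). Indeed, at a prime where $\psi(h)$ is a generator, we may use $h$. At any other prime, we may use the same $g$ as before, because $\psi'(g)-\psi(g)\in\psi(h)\Oo_{\deg g-\deg h}$. So we may assume that $\psi(x_j)\in P_j$.

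\medskip

\noindent\textbf{Step 2}. We construct the deformation ring.

Let $R_0$ be the power series ring over $\Kk[[s]]$ in $\kappa$ variables, viewed as coordinates on $\bigoplus P_j$ centered at $(\psi(x_j))_j$. Let $\mathbf x_j\in P_j\otimes R_0$ be the universal elements. Let $Q$ be the product of the completed local rings of $\Oo$ at the generic points of the $C_l$. Then $Q/\Oo_m$ is $s$-adically complete and has no $s$-torsion. Hence $Q=\Oo_m\oplus Q_m$, where $Q_m$ is the completion of a free $\Kk[[s]]$-module.

Since $\psi(h)$ is a unit of $Q$, \'etaleness gives a unique lift
$$\Psi: S[1/h]\to Q\,\widehat\otimes_{\Kk[[s]]}R_0$$
of $\psi$ with $\Psi(x_j)=\mathbf x_j$. Let $I\subset R_0$ be the ideal generated by the coordinates of the $Q_m$-components of $\Psi(g)$, for all $m$ and all $g\in S_m$. For a quotient $R$ of $R_0$, we have $IR=0$ if and only if $\Psi$ sends each $S_m$ into $\Oo_m\widehat\otimes R$.

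\medskip

\noindent\textbf{Step 3}. We show that $\dim R_0/(I,s)\geq\kappa-e$.

Let $\mathfrak q\supset I$ be the prime generated by the $\kappa$ variables. Put $K:=\Kk((s))$ and $R':=(R_0)_{\mathfrak q}$. It suffices to show that $IR'$ is generated by $e$ elements. Indeed, Krull's theorem then gives $\dim R'/IR'\geq\kappa-e$, so $\dim R_0/I\geq\kappa-e+1$, and we apply Krull's theorem to $s$.

Let $\Lambda$ be an Artinian quotient of $R'$. The image of $R_0$ in $\Lambda$ is finite and flat over $\Kk[[s]]$. So $I\Lambda=0$ if and only if the unique lift $S[1/h]\to(\Frac\Oo)\otimes_K\Lambda$ of $\psi$ with $x_j\mapsto\mathbf x_j$ sends each $S_m$ into $\Oo_m[1/s]\otimes_K\Lambda$. By \'etaleness, this holds automatically at those maximal ideals of the Dedekind ring $\Oo[1/s]$ at which $\psi(h)$ generates $\Oo_{\deg h}$.

Let $\mathcal A$ be the semilocal ring of $\Oo[1/s]$ at the remaining maximal ideals. After trivializing the $\Gamma_j$ on $\Spec\mathcal A$, the homomorphism $\psi$ becomes a morphism $\phi:\Spec\mathcal A\to W$, by Definition \ref{defn: test}(3). Thus $I\Lambda=0$ if and only if $\phi$ extends to a morphism $\Spec(\mathcal A\otimes_K\Lambda)\to W$ with the prescribed values of the $x_j$. The module
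$$\mathrm{Ob}:=\operatorname{coker}\big(dx:\phi^*T_W\to\mathcal A^d\big)$$
has dimension $(\ddiv\psi(J)+\Gamma_{\deg J})\cdot\ddiv s=e$ over $K$.

For $k\gg0$, put $\Lambda:=R'/(I+\mathfrak q^k)$ and $\Lambda':=R'/(\mathfrak qI+\mathfrak q^k)$. By the Artin--Rees lemma, the kernel of $\Lambda'\to\Lambda$ is $\bar I:=IR'/\mathfrak qIR'$. Since $W$ is smooth, the extension of $\phi$ over $\Lambda$ lifts to a morphism over $\Lambda'$. Comparing its $x_j$ with the prescribed ones gives a class in $\mathrm{Ob}\otimes_K\bar I$. If we divide $\Lambda'$ by the span of the $e$ components of this class, then the lift can be corrected by a section of $\phi^*T_W$ to have the prescribed values. So $I$ vanishes in that quotient. Hence these $e$ components span $\bar I$, as required.

\medskip

\noindent\textbf{Step 4}. We count conditions on the special fiber.

Let $R$ be an integral quotient of $R_0/(I,s)$ of dimension $\geq\kappa-e$, and $L$ an algebraic closure of $\Frac R$. For each $l$, $\Psi$ induces a homomorphism
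$$\gamma_l: S\to R[[\sigma_l]][\sigma_l^{-1}],\qquad\gamma_l(S_m)\subset\sigma_l^{-\lfloor\xi_l\cdot m\rfloor}R[[\sigma_l]].$$
The $\gamma_l(x_j)$ are Laurent polynomials whose coefficients topologically generate $R$ over $\Kk$. So the field generated by these coefficients has transcendence degree
\begin{equation}\label{eq: trdeg lower}
T\geq\dim R\geq\sum_j(\dim\tilde P_j-\delta_{n_j})-e.
\end{equation}

By Weierstrass preparation, $\sigma_l^{\lfloor\xi_l\cdot\deg h\rfloor}\gamma_l(h)$ is a unit times a distinguished polynomial of degree $\leq e_0$. Let $\Sigma_l\subset L$ be the set of its non-zero roots, and put $\nu:=\sum_l\#\Sigma_l$. For $c\in\Sigma_l\cup\{0\}$, the ring $R[c]$ is complete local and $c$ lies in its maximal ideal. So we may substitute $\sigma_l=c+\tau$, and we obtain $\gamma_{l,c}: S\to L((\tau))$. This homomorphism is $\xi_l$-regular if $c=0$, and $0$-regular otherwise. As $J$ divides a power of $h$, Weierstrass preparation also gives
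\begin{equation}\label{eq: conservation}
\ord_l\psi(J)=\sum_{c\in\Sigma_l\cup\{0\}}\ord\gamma_{l,c}(J).
\end{equation}

Lemma \ref{lem: arc} applies to each $\gamma_{l,c}$ with our $N$. Let $dN-\chi_{l,c}$ be the transcendence degree which appears there. The polynomial $\sigma_l^{b_{l,j}}\gamma_l(x_j)$ is determined by the points $c$, its expansions modulo $\tau^N$ at these points, and its quotient on division by $\prod_c(\sigma_l-c)^N$. This quotient has $N_1+b_{l,j}-N(1+\#\Sigma_l)$ coefficients. Hence $T\leq\nu+\sum_j\dim\tilde P_j-\sum_{l,c}\chi_{l,c}$. By \eqref{eq: trdeg lower},
\begin{equation}\label{eq: total}
\sum_{l,c}\chi_{l,c}\leq\nu+e+\sum_j\delta_{n_j}.
\end{equation}

For $c\neq0$, the valuation given by Lemma \ref{lem: arc} is positive on $h$. So Lemma \ref{lem: segment}(2) gives $\chi_{l,c}\geq 1+\ord\gamma_{l,c}(J)$. For $c=0$, we get a $\xi_l$-regular integral valuation $w_l$ with
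$$\chi_{l,0}\geq a_\omega(w_l)+\ord\gamma_{l,0}(J)+\sum_jb_{l,j}.$$
We substitute these inequalities in \eqref{eq: total}, and use \eqref{eq: colength}, \eqref{eq: conservation}, and the definition of $e$. The result is
$$\sum_l\Big(a_\omega(w_l)+\xi_l\cdot\big(\textstyle\sum_jn_j-\deg J\big)\Big)\leq d\delta.$$
Since $\sum_jn_j-\deg J=e_1$, the proposition follows.
\end{proof}

\section{Discrepancies across a flip}\label{sec: local}

\begin{proof}[Proof of Theorem \ref{thm: local}]
Exchanging $X$ and $X^+$ only rescales $\ell$. So we may assume that $\Exc(X/Z)$ meets $X_\sm$. Changing $C$ also only rescales $\ell$, so we may assume that $C$ meets $X_\sm$. We may shrink $Z$ to an affine neighborhood of the image of $C$.

Replacing the $D_j$ by linearly equivalent divisors translates $z(u)$ and $z^+(u)$ by the same integral vector, whose first coordinate is $0$. So we may assume that no $D_j$ contains $C$ in its support. As $\ell$ is rational, we may also assume that $\theta>0$.

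\medskip

\noindent\textbf{Step 1}. We construct a surface germ.

Intersect $n-2$ general hypersurfaces of large degree containing $C$, and take a component $\Sigma\supset C$. It is a surface, and $\Sigma\setminus C$ meets $\Sing X\cup\Exc(X/Z)$ in a finite set. Let $\tilde\Sigma\to\Sigma$ be a resolution and $\tilde C\subset\tilde\Sigma$ a curve dominating $C$. Let $\bar\Sigma$ be the normalization of the image of $\Sigma$ in $Z$. The birational morphism $\tilde\Sigma\to\bar\Sigma$ contracts $\tilde C$ to a point $o$.

Let $G$ be an exceptional divisor over $o$ with $-G$ relatively ample. For $k\gg0$, both $-kG$ and $-kG+\tilde C$ are very ample over a neighborhood of $o$. In one of them, the coefficient of $\tilde C$ is prime to $p$. A general section of that divisor is a function $s_0$ on a neighborhood of $o$. By Bertini's theorem, its divisor on $\bar\Sigma$ is reduced and has no component in the support of any $D_j$. Moreover, $b:=\ord_{\tilde C}s_0$ is prime to $p$.

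The ring $\Oo':=\widehat\Oo_{\bar\Sigma,o}[s]/(s^b-s_0)$ is local, Cohen--Macaulay, and regular in codimension one. So it is normal. The curve germ $\Spec\Oo'/s$ is reduced; let $\delta_0$ be its $\delta$-invariant. The extension is unramified over $\tilde C$, so $s$ has order one along any divisor $E_0$ over $\tilde C$.

Let $V\to\Spec\Oo'$ be a resolution which contains $E_0$ and has a morphism $f: V\to X$. Let $E_0,\dots,E_k$ be its exceptional curves. Then $f(E_0)=C$, and $f$ sends the complement of $\bigcup E_i$ to $X_\sm$. The matrix $\Omega:=-(E_i\cdot E_j)$ is positive definite, and its inverse has non-negative entries. We have $f^*D_m\cdot E_i=(\ell\cdot m)v_i$, where $v_i\geq0$ and $v_0>0$. Hence
$$\beta:=(\Omega^{-1})_{00}>0,\qquad\mu:=(\Omega^{-1}v)_0>0.$$

\medskip

\noindent\textbf{Step 2}. We apply Frobenius and add branches.

Let $q$ be a power of $p$. Replace $\Oo'$, $s$, and $V$ by $\Oo'^{1/q}$, $s^{1/q}$, and $V^{1/q}$, and compose $f$ with the $\Kk$-morphism $V^{1/q}\to V$. As $\Kk$ is perfect, $\Omega$ and $\delta_0$ do not change, and $s$ still has order one along $E_0$. The vector $v$ is replaced by $qv$.

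Let $V'\to V$ be the blow-up of $r'$ general points of $E_0$, with exceptional curves $C_1,\dots,C_{r'}$. The function $s$ has order one along each $C_l$. Each $C_l$ is mapped to a point of $X_\sm$ outside the supports of the $D_j$. Let $E_i'$ be the strict transform of $E_i$.

Take a transversal curve germ at a general point of each $C_l$. The sum of these germs is a Cartier divisor on $V'$ whose base locus contains no complete curve. It is semi-ample by Zariski's theorem. It defines a contraction $V'\to V''$ over $\Spec\Oo'$ onto a normal surface, which contracts exactly the connected curve $\bigcup E_i'$ to a point $o''$. Let $\Oo$ be the completed local ring of $V''$ at $o''$.

The curve $C'':=\{s=0\}\subset V''$ is generically reduced, hence reduced, and it is smooth away from $o''$. Its branches at $o''$ are the old branches and $C_1,\dots,C_{r'}$. We claim that its $\delta$-invariant is
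$$\delta=\delta_0+r'.$$
Let $\tilde C''$ be the normalization of $C''$. Its complete components are rational, so $H^1(\Oo_{\tilde C''})=0$, and
$$\delta=\dim H^0(\Oo_{\tilde C''})/H^0(\Oo_{C''})+\dim H^1(\Oo_{C''}).$$
The modules $H^0(\Oo_{C''})/(\Oo'/s)$ and $H^1(\Oo_{C''})$ are the kernel and cokernel of $s$ on the finite length module $H^1(\Oo_{V''})$. So they have the same dimension. Thus $\delta=\dim H^0(\Oo_{\tilde C''})/(\Oo'/s)=\delta_0+r'$.

\medskip

\noindent\textbf{Step 3}. We define a test surface and compute the $\xi_l$.

Let $f': V'\to X$ be the induced morphism, and let $\Gamma_j$ be the divisor on $\Spec\Oo$ induced by the pushforward of $f'^*D_j$. Define $\psi(gy^m):=f'^*g$ for $g\in H^0(X,D_m)$. Every prime of height one of $\Oo$ has its center in $X_\sm$, where the $D_j$ are Cartier. So the $\Gamma_j$ are integral and $\psi(S_m)\subset\Oo_m$. For Definition \ref{defn: test}(3), take a section of a sufficiently ample Cartier divisor $D_m$ which vanishes on $\Sing X$ and not at the center of the given prime. Thus we have a test surface.

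The numerical pullback of $\Gamma_m$ is $f'^*D_m+\sum g_iE_i'$, where the vector $g=(g_i)$ is determined by orthogonality to the $E_i'$. The blow-ups lower $E_0^2$ by $r'$ and change no other entry of the intersection matrix. So
$$\Omega g+r'g_0\,(1,0,\dots,0)=q(\ell\cdot m)v.$$
Applying $\Omega^{-1}$, we get $g_0(1+r'\beta)=q\mu\,(\ell\cdot m)$. For $l\leq r'$, the divisor $f'^*D_m$ is zero near $C_l$, and $C_l$ meets $\bigcup E_i'$ transversally at one point of $E_0'$. Hence $\Gamma_m\cdot C_l=g_0$, that is,
$$\xi_l=\theta'\ell\quad\text{for }l\leq r',\qquad\text{where }\theta':=\frac{q\mu}{1+r'\beta}.$$

\medskip

\noindent\textbf{Step 4}. We take $r':=\lfloor q\mu/(\beta\theta)\rfloor$ and let $q\to\infty$.

Then $r'\to\infty$ and $\theta'\to\theta$. All terms of the sum in Proposition \ref{prop: count} are non-negative by Lemma \ref{lem: segment}(1). So for some $l\leq r'$,
$$a_\omega(w_l)+\xi_l\cdot e_1\leq(n+\rho)\Big(1+\frac{\delta_0}{r'}\Big).$$
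For $q\gg0$, the theorem follows from Lemma \ref{lem: segment}(1) applied to $w_l$.
\end{proof}

\section{Limits of discrepancies}\label{sec: limits}

In this section, $(X,B,\Mm)$ is as in Theorem \ref{thm: smooth locus} and $\pi: Y\to X$ is a log resolution. We fix an infinite MMP with scaling of an ample $\Rr$-divisor $A$ such that $\lambda_i\to0$. The arguments are those of \cite[Section 3]{OAI26}, with test ideals in place of multiplier ideals.

\subsection{Uniform approximation}

For a big $\Qq$-divisor $P$ on $Y$, let $u\|P\|$ be the asymptotic order of vanishing of $P$ along $u$. For a positive integer $k$, let $\tau(k\|P\|)$ be the asymptotic test ideal. We use the following facts from \cite{HY03,Mus13}.
\begin{itemize}
\item[(i)] If $P'-P$ is ample, then $\tau(k\|P\|)\subset\tau(k\|P'\|)$.
\item[(ii)] If $L$ is Cartier, $L-kP$ is ample, and $H$ is very ample, then the sheaf $\tau(k\|P\|)\otimes\Oo_Y(K_Y+L+(\dim Y+1)H)$ is globally generated \cite[Theorem A]{Mus13}.
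\item[(iii)] For every integral valuation $u$,
$$k\,u\|P\|-a(u,Y)\leq u(\tau(k\|P\|))\leq k\,u\|P\|.$$
\end{itemize}
The first inequality in (iii) holds because test ideals are contained in multiplier ideals, computed on any normal model. The second holds because, by subadditivity, the base ideal of $|mkP|$ is contained in $\tau(k\|P\|)^m$ for sufficiently divisible $m$.

\begin{lem}\label{lem: uniform}
For every positive integer $k$, there exist a non-zero ideal $\tau_k\subset\Oo_Y$ and an integer $i(k)$, such that
$$\frac{u(\tau_k)}{k}\leq a_i(u)-a_0(u)\leq\frac{u(\tau_k)+a(u,Y)}{k}$$
for all $i\geq i(k)$ and all integral valuations $u$.
\end{lem}
\begin{proof}
For an $\Rr$-divisor $P$ on $Y$ with pushforward $P_{X_i}$ on $X_i$, put $d_i(u,P):=u(P)-u(P_{X_i})$. This is linear in $P$ and vanishes on principal divisors. Let $D:=\pi^*(K_X+B+\Mm_X)$. Then $d_i(u,D)=a_i(u)-a_0(u)$.

Choose $\Qq$-divisors $P_j$ converging to $D$ in a finite-dimensional space of divisors, such that $P_j-D$ and $P_j-P_{j+1}$ are ample. Fix $j$, and take $i$ so large that $P_j-D-\lambda_i\pi^*A$ is ample. The first $i$ steps of the MMP are $(K_X+B+\Mm_X+\lambda_iA)$-non-positive. So on a normal model dominating $Y$ and $X_i$, the pullback of $P_j$ is the sum of a nef and big divisor and an effective divisor whose value at $u$ is $d_i(u,D+\lambda_i\pi^*A)$. By the negativity lemma, $d_i(u,\pi^*A)\leq0$. Nef and big divisors have asymptotic order zero. Hence $P_j$ is big, and
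\begin{equation}\label{eq: lower}
u\|P_j\|\leq d_i(u,D)\quad\text{for all }u\text{ and all such }i.
\end{equation}

On the other hand, if $0\leq G\sim_\Qq P_j$, then $u(G)=d_i(u,P_j)+u(G_{X_i})\geq d_i(u,P_j)$. So
\begin{equation}\label{eq: upper}
d_i(u,P_j)\leq u\|P_j\|\quad\text{for all }u,i,j.
\end{equation}

By (i), the ideals $\tau(k\|P_j\|)$ decrease with $j$. By (ii), they are all globally generated after twisting by one line bundle. So they are equal to a fixed ideal $\tau_k$ for $j\geq j(k)$. The first inequality of the lemma follows from (iii) and \eqref{eq: lower} with $j=j(k)$. The second follows from (iii) and \eqref{eq: upper} by letting $j\to\infty$.
\end{proof}

\subsection{Countability}

\begin{prop}\label{prop: countable}
There exists a countable set $\Ee\subset\Rr$ with the following property. For $i$ in an infinite set, let $u_i$ be an integral valuation and $c_i\in[a_i(u_i),a_{i+1}(u_i)]$. If $c_i$ converges to a real number $c$, then $c\in\Ee$.
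\end{prop}
\begin{proof}
Choose a countable algebraically closed subfield $F\subset\Kk$ over which $Y$ and all $\tau_k$ are defined, with model $Y_F$. The field $F(Y_F)$ has countably many integral valuations. Let $\Ee_1$ be the set of those limits $\lim_{k}v(\tau_k)/k$ which exist, where $v$ runs over these valuations. Let $\Ee_0$ be the countable set of values of $a_0$ on integral valuations. We show that $\Ee:=\Ee_0+\Ee_1$ works.

We have $a_0(u_i)\leq c_i$. By \eqref{eq: uniform klt}, there is $C$ with $a(u_i,Y)\leq C$ for all $i$. Effective divisors on the smooth variety $Y$ have positive lc thresholds. So $u_i$ is bounded on every fixed divisor on $Y$. After passing to a subsequence, $a_0(u_i)$ is constant. By a diagonal argument, we may also assume that $u_i(f)$ is eventually constant for every $f\in F(Y_F)^*$. The eventual values define a $\Zz$-valued valuation $v$ of $F(Y_F)$ which is trivial on $F$.

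If $v$ has a center on an affine model $U$ of $F(Y_F)$, then $u_i$ has a center on $U_\Kk$ for $i\gg0$, as we see by testing generators of $\Oo(U)$. In particular, $u_i(\tau_k)=v(\tau_k)$ for $i\gg0$.

We claim that $v$ is an integral valuation. Suppose not. Then $v$ is non-trivial, and its center on every smooth model has codimension $\geq2$. Repeatedly shrink the model so that the center is smooth, and blow it up. After $k$ steps, we obtain a smooth affine model $U\to Y_F$ whose Jacobian $g$ satisfies $v(g)\geq k$. For $i\gg0$,
$$C\geq a(u_i,Y)=a(u_i,U_\Kk)+u_i(g)\geq k.$$
This is impossible for $k>C$, and the claim follows.

By Lemma \ref{lem: uniform}, $c-a_0(u_i)$ lies between $v(\tau_k)/k$ and $(v(\tau_k)+C)/k$ for every $k$. So it belongs to $\Ee_1$.
\end{proof}

\section{Termination with scaling}

We first deal with singular points of codimension two. The argument is in the spirit of \cite{Sho04} and does not use the scaling.

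\begin{lem}\label{lem: codim two}
Let $(X,B,\Mm)$ and $X_i$ be as in Theorem \ref{thm: smooth locus}. Then only finitely many flips have a flipping or flipped locus which contains a singular point of codimension two.
\end{lem}
\begin{proof}
Let $\mathcal D$ be the set of prime divisors $E$ over $X$ such that $a_0(E)\leq1$ and $E$ is exceptional over some $X_i$. Only finitely many divisors are contracted by the MMP, so $\mathcal D$ is finite. By \eqref{eq: uniform klt}, $a_i(E)\geq\epsilon_0$ for every $i$ and every prime divisor $E$.

Let $x\in X_i$ be a singular point of codimension two. Let $V$ be the minimal resolution of $\Spec\Oo_{X_i,x}$, with exceptional curves $E_1,\dots,E_k$, and put $\alpha_j:=a_i(E_j)$. The divisor
$$K_V+B_V+\Mm_V+\sum(1-\alpha_j)E_j$$
is trivial on each $E_l$, where $B_V$ is the strict transform of $B_i$. The divisor $K_V$, the components of $B_V$, and the traces on $V$ of the nef b-Cartier summands of $\Mm$ are relatively nef Cartier divisors. By the negativity lemma, $\alpha_j\leq1$. So $E_j\in\mathcal D$, and $k\leq\#\mathcal D$.

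We compute degrees on $E_l$ over the field $H^0(\Oo_{E_l})$. Put $w_l:=-\deg E_l|_{E_l}$, $e_{j,l}:=\deg E_j|_{E_l}$, and $\beta_l:=\deg(B_V+\Mm_V)|_{E_l}$. By adjunction,
$$\alpha_lw_l+\sum_{j\neq l}(1-\alpha_j)e_{j,l}+\beta_l=2\chi(\Oo_{E_l}).$$
The left side is positive, so both sides are equal to $2$. Hence $w_l\leq2/\epsilon_0$, and $\beta_l$ lies in a finite set depending only on the coefficients of $B$ and $\Mm$. For $j\neq l$, the non-negative integers $e_{j,l}$ and $e_{l,j}$ vanish simultaneously, and $e_{j,l}e_{l,j}<w_jw_l$ by negative definiteness. So only finitely many of these linear systems occur, and each has a unique solution. Thus the $\alpha_j$ lie in a finite set $\Gamma$ independent of $i$ and $x$.

For each flip as in the statement, there is therefore $E\in\mathcal D$ such that $a_i(E)<a_{i+1}(E)$ and one of these two numbers lies in $\Gamma$. As $a_i(E)$ is non-decreasing in $i$, this happens finitely many times.
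\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: smooth locus}]
Part (2) follows from part (1) and Lemma \ref{lem: codim two}. Suppose that (1) fails for infinitely many flips. From Step 2 on, $i$ runs over the indices of these flips.

\medskip

\noindent\textbf{Step 1}. We reduce to the case $\lambda_i\to0$.

Let $\lambda:=\lim\lambda_i$. By assumption, $\lambda<\lambda_i$ for all $i$. So our sequence is an MMP with scaling of $A$ for $(X,B,\Mm+\lambda\overline A)$, with scaling numbers $\lambda_i-\lambda$. This generalized pair is NQC and klt, and has the same log resolution. We replace $\Mm$ by $\Mm+\lambda\overline A$. Let $\Ee$ be the set given by Proposition \ref{prop: countable}.

\medskip

\noindent\textbf{Step 2}. We choose a residue class which avoids $\Ee$.

On $X_i$, let $D_1:=-K_{X_i}$. Let $D_2,\dots,D_\rho$ be the images of the components of $B$ and the traces of the $\Mm_k$. Let $c_2,\dots,c_\rho>0$ be their coefficients in $B$ and $\Mm$. The number $\rho$ and the linear form
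$$\mathfrak a(z):=z_1-\sum_{j\geq2}c_jz_j$$
do not depend on $i$. Let $\ell_i\in\Qq^\rho$ be the vector of degrees of the $D_j$ on a flipping curve. As $K_{X_i}+B_i+\Mm_{X_i}$ is negative on this curve, $\mathfrak a(\ell_i)>0$.

Let $H_i\subset\Rr^\rho/\Zz^\rho$ be the image of $\Rr\ell_i$. After passing to a subsequence, the circles $H_i$ converge in the Hausdorff metric to a closed connected subgroup $H$. It is the image of a rational subspace $V\subset\Rr^\rho$.

Let $V_0$ be the span of the rational vectors in $\ker\mathfrak a$. The image of each $H_i$ in the torus $\Rr^\rho/(V_0+\Zz^\rho)$ is a non-trivial subgroup. A torus has no small subgroups, so the image of $H$ is non-trivial. Hence $V\not\subset V_0$. As $V$ is rational, $\mathfrak a$ is non-zero on $V$. So we can choose $\alpha\in V$ such that
\begin{equation}\label{eq: avoid}
\mathfrak a(\alpha)\notin\Ee+\mathfrak a(\Zz^\rho),
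\end{equation}
because the right side is countable. Choose $\theta_i\in\Rr$ such that $\theta_i\ell_i\to\alpha$ in $\Rr^\rho/\Zz^\rho$.

\medskip

\noindent\textbf{Step 3}. We derive a contradiction.

Apply Theorem \ref{thm: local} to the $i$-th flip, with $\theta=\theta_i$ and $\epsilon$ sufficiently small depending on $i$. We get integral valuations $u_i$ and points $z^{(i)}\in[z(u_i),z^+(u_i)]$ such that $z^{(i)}_1<\dim X+\rho+1$ and $z^{(i)}\to\alpha$ in $\Rr^\rho/\Zz^\rho$.

From the coordinate of $z^{(i)}$ which corresponds to $\Mm_k$, subtract the integer $u_i(\Mm_k)$. This does not change the class of $z^{(i)}$ modulo $\Zz^\rho$. By \eqref{eq: discrepancy}, all coordinates of $z^{(i)}$ are now non-negative, and
$$\mathfrak a(z^{(i)})\in[a_i(u_i),a_{i+1}(u_i)].$$
In particular $\sum_{j\geq2}c_jz_j^{(i)}\leq z_1^{(i)}$, so the $z^{(i)}$ are bounded. A subsequence converges to a point $z\in\alpha+\Zz^\rho$. By Proposition \ref{prop: countable}, $\mathfrak a(z)\in\Ee$. This contradicts \eqref{eq: avoid}.
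\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: fourfold} and Corollary \ref{cor: small sing}]
By Lemma \ref{lem: general A}, it suffices to exclude an infinite MMP whose scaling numbers are not eventually constant. Let $n=\dim X$. For every flip we have
\begin{equation}\label{eq: dimension}
\dim F_i+\dim F_i^+\geq n-1
\end{equation}
(cf.\ \cite[Lemma 5-1-17]{KMM87}). Indeed, the pullbacks of the two log canonical divisors to the normalized graph of $X_i\bir X_{i+1}$ are different. So the normalized graph contains a prime divisor which is exceptional over $Z_i$, and this divisor maps finitely to $F_i\times F_i^+$.

If $n\leq4$, then Theorem \ref{thm: smooth locus}(2) gives $\dim F_i+\dim F_i^+\leq2(n-3)<n-1$ for $i\gg0$. In the situation of Corollary \ref{cor: small sing}, Theorem \ref{thm: smooth locus}(1) gives $\dim F_i+\dim F_i^+\leq n-2$ for $i\gg0$. Both contradict \eqref{eq: dimension}.
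\end{proof}

\end{document}
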